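\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}

\def\ML{\mathscr{M\!L}}
\def\T{\mathcal{T}}
\def\E{\mathcal{E}}
\def\Mod{\operatorname{Mod}}
\def\Ext{\operatorname{Ext}}
\def\diam{\operatorname{diam}}
\def\supp{\operatorname{supp}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\e{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The Teichm\"uller metric is coarsely injective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an oriented surface of finite type. We prove that balls for the Teichm\"uller metric which meet pairwise have a common point once their radii are increased by $\frac12\log|\chi(S)|+O(1)$. For closed surfaces a logarithmic increase is necessary. Such a property was known only after replacing the metric by a quasi-isometric one. We also identify the injective hull of Teichm\"uller space with a space of self-polar sets of measured laminations, and we classify the sets of laminations with bounded pairwise intersection numbers. The method is to average laminations into a geodesic current and to read off a Riemann surface from it.
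\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Let $S$ be a connected oriented surface of genus $g$ with $n$ punctures. Assume that $\xi:=3g-3+n\geq 1$ and write $\chi$ for its Euler characteristic. We denote by $\T=\T(S)$ its Teichm\"uller space, by $d$ the Teichm\"uller metric, by $\Mod(S)$ the mapping class group, and by $\ML=\ML(S)$ the space of compactly supported measured laminations, with intersection form $\iota$.

\begin{defi}[Coarse injectivity]
A metric space is \emph{$\delta$-coarsely injective} if, for every non-empty family of points $x_i$ and radii $r_i\geq0$ with $d(x_i,x_j)\leq r_i+r_j$ for all $i,j$, there is a point $x$ with $d(x,x_i)\leq r_i+\delta$ for all $i$. It is \emph{injective} if one can take $\delta=0$.
\end{defi}

Injective spaces are exactly those into which $1$-Lipschitz maps can always be extended \cite{AP}. Every metric space lies in a smallest injective one, its \emph{injective hull} \cite{Isb,Lang}. The purpose of this article is to show that $(\T,d)$ is coarsely injective and to describe its hull.

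\subsection{Motivation}
The Teichm\"uller metric fails the usual tests for non-positive curvature as soon as $\xi\geq2$. It is not Busemann convex \cite{Mas}, it is not Gromov hyperbolic \cite{MW}, and geodesics with nearby endpoints need not fellow travel \cite[Theorem D]{Raf}. Coarse injectivity is a form of non-positive curvature that is compatible with all three facts and that controls distances up to an additive error.

The non-binding case of Theorem \ref{thm:B} uses the work of Erlandsson--Mondello \cite{EM}. They study $\ML$ inside the convex cone of geodesic currents. There every element splits into a laminational part and a binding part, and binding currents behave like points of Teichm\"uller space. A ball in $\T$ can be encoded by a set of laminations. Laminations that cross cannot be added in $\ML$, but they can be added as currents, and a suitable sum tells us where to look for a common point of the balls.

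\subsection{Notational conventions}
Curves are essential, non-peripheral, and taken up to isotopy. A \emph{weighted curve} is a positive multiple of a simple closed curve. Subsurfaces may be empty or disconnected. For a subsurface $A$, the spaces $\T(A)$ and $\ML(A)$ are the products of those of its components, regarded as punctured surfaces, and extremal length is summed over the components.

For $X\in\T$ we write $\ell_X$ for hyperbolic length and $\Ext_X$ for extremal length, and we put
\[
|\lambda|_X:=\Ext_X(\lambda)^{1/2},\qquad B_X:=\{\lambda\in\ML\ :\ |\lambda|_X\leq1\}.
\]
For non-empty $K,K'\subset\ML$ we put
\[
\pair{K}{K'}:=\sup\{\iota(\lambda,\mu)\ :\ \lambda\in K,\ \mu\in K'\},\qquad
K^\circ:=\{\mu\in\ML\ :\ \pair{K}{\mu}\leq1\}.
\]
We say that $K$ \emph{binds} if $\pair K\mu>0$ for every $\mu\neq0$. An \emph{absolute} constant does not depend on anything, not even on $S$.

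\subsection{Coarse injectivity up to quasi-isometry}
Geodesic Gromov hyperbolic spaces are coarsely injective \cite{CE,Lang}, and this covers the case $\xi=1$. In general, Haettel--Hoda--Petyt \cite{HHP} proved that every hierarchically hyperbolic space is quasi-isometric to a coarsely injective space. Their theorem applies to $\T$. Independently, Durham--Minsky--Sisto \cite{DMS} constructed a bicombing of $\T$ by quasi-geodesics.

These results do not decide the question for the metric $d$ itself, because coarse injectivity is not a quasi-isometry invariant. For instance, the Euclidean plane is bi-Lipschitz to the injective $\ell^\infty$-plane but is not coarsely injective. As far as we know, the question has remained open for every $\xi\geq2$. Its analogue for many classical symmetric spaces with suitable Finsler metrics was answered by Haettel \cite{Hae}.

\subsection{Main results}
Our first result answers the question and finds the order of growth of the best constant for closed surfaces.

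\begin{maintheorem}[Coarse injectivity of $\T$]\label{thm:A}
There is an absolute constant $C_0$ such that $(\T(S),d)$ is $\delta_S$-coarsely injective, where
\[
\delta_S:=\tfrac12\log\big(C_0|\chi|\big).
\]
If $g\geq1$, then it is not $\delta$-coarsely injective for any $\delta<\frac14\log g$.
\end{maintheorem}

We do not determine the exact coefficient of $\log g$, which lies between $\frac14$ and $\frac12$.

Minsky's inequality $\iota(\lambda,\mu)\leq|\lambda|_X|\mu|_X$ shows that laminations which are short on one Riemann surface have small intersection numbers. Theorem \ref{thm:A} follows from a converse, valid for arbitrary sets of laminations.

\begin{maintheorem}[Classification of sets of bounded intersection]\label{thm:B}
Let $K\subset\ML$ be non-empty with $\pair KK<\infty$. There are a subsurface $A$, a geodesic lamination $\Lambda$ that misses the interior of $A$, and a point $X\in\T(A)$, such that every $\mu\in K$ is a sum $\mu_\Lambda+\mu_A$ with $\mu_\Lambda$ supported in $\Lambda$, with $\mu_A\in\ML(A)$, and with
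\[
\Ext_X(\mu_A)\leq C_0\,|\chi(A)|\,\pair KK .
\]
If $K$ binds, one can take $A=S$ and $\Lambda=\emptyset$, and $X$ can be chosen to be fixed by any given finite subgroup of $\Mod(S)$ that preserves $K$.
\end{maintheorem}

Conversely, by Minsky's inequality, a set of this shape satisfies $\pair KK\leq\sup\Ext_X(\mu_A)$. The proof of Theorem \ref{thm:B} has three steps.
\begin{itemize}
\item The standard decomposition of a current \cite{EM}, applied to an average of $K$, produces $A$ and $\Lambda$ and reduces the problem to binding sets (Section \ref{sec:class}).
\item For a binding set, the hyperbolic surface that minimizes the largest length in $K$ also minimizes the length of one average of $K$. That length is controlled by the self-intersection of the average (Proposition \ref{prop:hyp}).
\item Replacing each thin collar by a suitable flat cylinder turns the bound on hyperbolic lengths into a bound on extremal lengths (Proposition \ref{prop:surgery}).
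\end{itemize}

\subsection{The injective hull and some consequences}
Let $\E$ be the set of compact subsets $K\subset\ML$ such that $K=K^\circ$.

\begin{maintheorem}[The injective hull of $\T$]\label{thm:C}
The formula $d(K,K')=\log\pair K{K'}$ defines a proper injective metric on $\E$. The map $X\mapsto B_X$ is a $\Mod(S)$-equivariant isometric embedding which identifies $\E$ with the injective hull of $\T$. Every point of $\E$ is within $\delta_S$ of $\T$.
\end{maintheorem}

Several statements about $\T$ now hold with sharp multiplicative constants.

\begin{maincor}[Geometry up to additive error]\label{cor:D}
Write $\delta=\delta_S$.
\begin{itemize}
\item[(a)] Every $1$-Lipschitz map to $\T$ from a non-empty subset of a metric space $Z$ extends to a map $F\colon Z\to\T$ with $d(F(z),F(z'))\leq d(z,z')+2\delta$.
\item[(b)] There are maps $\sigma_{XY}\colon[0,1]\to\T$ going from $X$ to $Y$ such that
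\begin{gather*}
\big|d(\sigma_{XY}(s),\sigma_{XY}(t))-|s-t|\,d(X,Y)\big|\leq2\delta,\\
d(\sigma_{XY}(t),\sigma_{X'Y'}(t))\leq(1-t)\,d(X,X')+t\,d(Y,Y')+2\delta,
\end{gather*}
and $d(\varphi\sigma_{XY}(t),\sigma_{\varphi X,\varphi Y}(t))\leq2\delta$ for all $\varphi\in\Mod(S)$.
\item[(c)] For every finite subgroup $H<\Mod(S)$ and every $X\in\T$,
\[
\tfrac12\diam(HX)\leq d(X,\operatorname{Fix}H)\leq\tfrac12\diam(HX)+\delta.
\]
\item[(d)] Let $\Sigma\subset\Mod(S)$ be finite and symmetric, with $1\in\Sigma$, and let $\tau(\Sigma)=\lim_k\frac1k\max_{\varphi\in\Sigma^k}d(X,\varphi X)$. Then
\[
\tau(\Sigma)\leq\inf_{Y\in\T}\max_{s\in\Sigma}d(Y,sY)\leq\tau(\Sigma)+2\delta .
\]
\end{itemize}
\end{maincor}

Part (b) improves the quasi-geodesics of \cite{DMS,HHP} to geodesics up to an additive error. Part (c) is a sharp form of Durham's theorem that almost fixed points are close to fixed points \cite{Dur}. The whole orbit must appear in it: Dowdall--Masur \cite[\S2]{DM} show that the distance to the fixed set of a periodic $\varphi$ can be about $d(X,\varphi X)$ rather than half of it. Part (d) is the analogue of estimates of Breuillard--Fujiwara \cite{BF} for hyperbolic and symmetric spaces.

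Finally, a \emph{$k$-system} is a set of simple closed curves that pairwise intersect at most $k$ times \cite{JMM}. The curves with $\Ext_X\leq k$ form one, and up to a constant there are no others.

\begin{maincor}[Structure of $k$-systems]\label{cor:E}
For $k\geq1$, every $k$-system is contained in $\{\Ext_X\leq C_0|\chi|k\}$ for some $X\in\T$. The largest size of a $k$-system lies between two positive multiples of $k^{\xi}$, with constants depending only on $S$.
\end{maincor}

\subsection{Outline of the paper}
Section \ref{sec:back} states the results that we quote. Sections \ref{sec:hyp} and \ref{sec:surgery} treat finite binding sets of weighted curves. Theorem \ref{thm:B} and the first half of Theorem \ref{thm:A} are proved in Section \ref{sec:class}. Theorem \ref{thm:C} and the second half of Theorem \ref{thm:A} are proved in Section \ref{sec:hull}, and the corollaries in Section \ref{sec:appl}.

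\subsection{Attributions}
Besides \cite{EM}, several ideas used here are due to others. Lemma \ref{lem:square} is a form of estimates of Aougab--Gaster--Patel--Sapir \cite{AGPS} and Aougab--Souto \cite{AS}. Aougab--Biringer--Gaster \cite{ABG} applied such estimates to $k$-systems, where they bound the average length of the curves. Bowditch \cite{Bow} used square tilings to find centres of triples of curves. Minimizing length functions goes back to Kerckhoff \cite{Ker83} and Wolpert \cite{Wol}, and was extended to currents by Hensel--Sapir \cite{HS}. Section \ref{sec:surgery} is modelled on Minsky's analysis of thin parts \cite{Min96}. Miyachi \cite{Miy} observed that $e^{d}$ is an intersection number. The space $\E$ is suggested by the spaces of norms in \cite{Hae}.

\section{Laminations, currents and lengths}\label{sec:back}

\subsection{Extremal length}
The function $(X,\lambda)\mapsto|\lambda|_X$ is continuous, $1$-homogeneous in $\lambda$, and positive for $\lambda\neq0$ \cite{Ker80}. Hence $B_X$ is a compact neighbourhood of $0$. Weighted curves are dense in $\ML$ \cite{FLP}.

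\begin{thm}[Distance and intersection; \cite{Ker80}, {\cite[Lemma 5.1]{Min93}}, \cite{GM}]\label{thm:ext}
For all $X,Y\in\T$ and $\lambda\in\ML$,
\[
\pair{B_X}{\lambda}=|\lambda|_X\qquad\text{and}\qquad e^{d(X,Y)}=\max_{\lambda\in B_Y}|\lambda|_X=\pair{B_X}{B_Y}.
\]
\end{thm}

We also use Jenkins--Strebel differentials \cite{Str}. For a weighted simple multi-curve $\sum w_j\alpha_j$ and $X\in\T$, there is an integrable holomorphic quadratic differential on $X$ whose flat surface is a union of cylinders of heights $w_j$ about the $\alpha_j$. Its area is $\Ext_X(\sum w_j\alpha_j)$. In particular, for a single curve $\alpha$ there is a differential $q$ of area $1$ such that $|\alpha|_X$ is the infimal $|q|^{1/2}$-length of a representative of $\alpha$.

\subsection{Hyperbolic length}
\begin{thm}[Convexity and properness; \cite{Ker83,Wol}]\label{thm:convex}
Any two points of $\T$ are joined by a Weil--Petersson geodesic. For every curve $\alpha$, the function $X\mapsto\ell_X(\alpha)$ is smooth and strictly convex along these geodesics. The sum of the length functions of a finite binding set of curves is proper.
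\end{thm}

\subsection{Geodesic currents}
The geodesic currents form a convex cone that contains $\ML$, and $\iota$ and $\ell_X$ extend linearly to sums of laminations \cite{Bon}. In speaking of currents we open the punctures into boundary components, as in \cite{EM}.

\begin{thm}[Standard decomposition; \cite{EM}, see also \cite{BIPP}]\label{thm:EM}
Every current is a sum $\lambda+\Gamma+\alpha$, where $\lambda$ is a measured lamination without closed leaves, $\Gamma$ is a simple multi-curve, and $\alpha$ is supported in a subsurface $A$ whose interior misses the supports of $\lambda$ and $\Gamma$. The current $\alpha$ binds each component of $A$. In particular $\iota(\alpha,\nu)>0$ for every non-zero $\nu\in\ML(A)$.
\end{thm}

\section{Binding sets and hyperbolic length}\label{sec:hyp}

We first bound the length of a single current, and then pass to a finite set by choosing the right average.

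\begin{lemma}[Length and self-intersection]\label{lem:square}
If the current $c$ is a finite sum of weighted curves, then
\[
\inf_{Y\in\T}\ell_Y(c)^2\leq4\pi|\chi|\,\iota(c,c).
\]
\end{lemma}
\begin{proof}
Write $c=\sum w_j\alpha_j$ with the $\alpha_j$ distinct. Adding further curves with small weights, or raising the weights slightly, does not decrease the left side and changes the right side arbitrarily little. Both sides are $2$-homogeneous. So we may assume that the $\alpha_j$ bind and that the $w_j$ are positive integers.

Realize the $\alpha_j$ as geodesics in some hyperbolic metric. Replace $\alpha_j$ by $w_j$ parallel strands, and perturb to remove triple points. We obtain a $4$-valent graph with $N=\frac12\iota(c,c)$ vertices, whose complementary regions are discs and once-punctured discs. The dual cell decomposition consists of $N$ quadrilaterals, with the punctures among its vertices. Declaring each quadrilateral to be a unit Euclidean square defines a point $Y\in\T$.

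Let $\rho$ be the density of the hyperbolic metric of $Y$ with respect to the flat one. The squares crossed by a strand form an immersed flat cylinder of height $1$, foliated by closed curves homotopic to that strand. So the hyperbolic length of the strand is at most the integral of $\rho$ over this cylinder. Together the cylinders cover each square twice. By Cauchy--Schwarz and Gauss--Bonnet,
\[
\ell_Y(c)\leq2\int\rho\leq2\sqrt{N}\sqrt{2\pi|\chi|}.\qedhere
\]
\end{proof}

\begin{prop}[A common hyperbolic metric]\label{prop:hyp}
Let $K$ be a finite binding set of weighted curves with $\pair KK\leq1$. There is $X\in\T$, fixed by the stabilizer of $K$, such that $\ell_X(\lambda)\leq2\sqrt{\pi|\chi|}$ for all $\lambda\in K$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:convex}, the function $F(Y)=\max_{\lambda\in K}\ell_Y(\lambda)$ is proper and strictly convex. It therefore has a unique minimum $X$, which is fixed by the stabilizer of $K$.

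Let $K_0=\{\lambda\in K:\ell_X(\lambda)=F(X)\}$. The differentials at $X$ of the length functions of the elements of $K_0$ have $0$ in their convex hull. Otherwise some tangent vector would decrease all these lengths, and hence would decrease $F$. So there are $p_\lambda\geq0$ with $\sum p_\lambda=1$ such that $X$ is a critical point for the length of the current
\[
c=\sum_{\lambda\in K_0}p_\lambda\lambda .
\]
By convexity, $X$ minimizes this length over all of $\T$. Moreover $\iota(c,c)\leq\pair KK\leq1$. Lemma \ref{lem:square} now gives
\[
F(X)=\ell_X(c)=\inf_Y\ell_Y(c)\leq2\sqrt{\pi|\chi|}.\qedhere
\]
\end{proof}

\section{From hyperbolic length to extremal length}\label{sec:surgery}

Hyperbolic length does not control extremal length in the thin part of $\T$. We repair this by changing the conformal structure inside the thin collars.

\begin{prop}[Collar surgery]\label{prop:surgery}
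There is an absolute constant $C_1$ with the following property. Let $K$ be a finite binding set of weighted curves with $\pair KK\leq1$, and let $X\in\T$. Then there is $X'\in\T$ such that
\[
|\lambda|_{X'}\leq C_1\,\ell_X(\lambda)+2\sqrt\xi\qquad\text{for all }\lambda\in K.
\]
If a finite group $H<\Mod(S)$ preserves $K$ and fixes $X$, then $X'$ can be chosen to be fixed by $H$.
\end{prop}

In the rest of this section $K$ and $X$ are fixed, and $C$ denotes absolute constants.

\subsection{Collars}
We refer to \cite[Chapter 4]{Bus} for the facts in this subsection. Let $\Gamma$ be the set of simple closed geodesics of $X$ of length at most $1/10$. It has at most $\xi$ elements. The standard collar $N_\gamma$ of a curve $\gamma\in\Gamma$ of length $l$ has an oriented conformal coordinate
\[
u+iv,\qquad u\in\RR/\ZZ,\quad|v|<v_0,\qquad\text{where }\cos(lv_0)=\tanh(l/2).
\]
In this coordinate the hyperbolic metric has density $l/\cos(lv)$. We have $v_0>10$, and the density lies between $1/2$ and $3$ when $v_0-1\leq|v|\leq v_0$. Put $N'_\gamma=\{|v|\leq v_0-1\}$.

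The collars are disjoint from each other and from the standard cusp neighbourhoods. Let $X_0$ be the complement of all these open sets. We will use the following.
\begin{itemize}
\item[(i)] Each point of $X_0$ is the centre of an embedded hyperbolic disc of radius $1/20$ that misses every $N'_\gamma$.
\item[(ii)] The boundary circles of $N_\gamma$ lie in $X_0$ and have length at most $3$.
\item[(iii)] A simple closed geodesic $\alpha\notin\Gamma$ avoids the cusp neighbourhoods and meets $N_\gamma$ in exactly $\iota(\alpha,\gamma)$ arcs. Each arc joins the two boundary circles, has $v$ monotone along it, and has length at least $1$.
\end{itemize}

\subsection{Twisting}
Fix $\gamma\in\Gamma$, and put $m(\lambda)=\iota(\lambda,\gamma)$ for $\lambda\in K$. The \emph{displacement} of an arc as in (iii) is the total change of $u$, lifted to $\RR$, as $v$ goes from $-v_0$ to $v_0$.

Two arcs with displacements $s$ and $s'$ cross at least $|s-s'|-1$ times. Indeed, they are graphs of functions of $v$, and they cross whenever the difference of these functions is an integer. In particular, the displacements of the arcs of one simple geodesic differ by at most $1$.

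When $m(\lambda)>0$, let $s(\lambda)$ be the displacement of one arc of the geodesic underlying $\lambda$. Distinct geodesics are in minimal position, so counting crossings inside $N_\gamma$ gives
\begin{equation}\label{eq:twist}
m(\lambda)\,m(\mu)\,\big(|s(\lambda)-s(\mu)|-3\big)\leq\iota(\lambda,\mu)\leq1
\end{equation}
whenever $\lambda,\mu\in K$ both cross $\gamma$. If they have the same underlying curve, the left side is negative and \eqref{eq:twist} is trivial.

Choose $\lambda_\gamma\in K$ for which $\bar m:=m(\lambda_\gamma)$ is maximal. We have $\bar m>0$ because $K$ binds. Set
\[
\theta:=s(\lambda_\gamma),\qquad M:=\max\{3,\bar m^{-2}\}.
\]
Then every $\lambda\in K$ satisfies
\begin{equation}\label{eq:M}
m(\lambda)\sqrt M\leq\sqrt3\,m(\lambda)+1,\qquad\bar m\sqrt M\geq1 .
\end{equation}
By \eqref{eq:twist}, the displacement $s$ of any arc of $\lambda$ satisfies
\begin{equation}\label{eq:s}
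|s-\theta|\leq\frac1{m(\lambda)\,\bar m}+4 .
\end{equation}

\subsection{The new conformal structure}
Map $N_\gamma$ to the flat cylinder $\RR/\ZZ\times(0,M)$ as follows. On the lower component of $N_\gamma\setminus N'_\gamma$, use a vertical translation. On the upper component, use a vertical translation composed with $u\mapsto u-\theta$. On $N'_\gamma$, interpolate affinely, with total shear $-\theta$. Pull back the conformal structure of the flat cylinder. Doing this for every $\gamma\in\Gamma$ defines a point $X'\in\T$.

The structures $X$ and $X'$ agree outside the sets $N'_\gamma$. In $X'$ the collar $N_\gamma$ is a flat cylinder of circumference $1$ and height $M$. An arc of displacement $s$ has displacement $s-\theta$ in the new coordinate.

\begin{proof}[Proof of Proposition \ref{prop:surgery}]
Let $\lambda=w\alpha\in K$. Let $q$ be the Jenkins--Strebel differential of $\alpha$ on $X'$, scaled to have area $1$. We must find a short representative of $\alpha$ for the metric $|q|^{1/2}$.

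On the discs in (i), the differential $q$ is holomorphic for $X$. By the mean value inequality, $|q|^{1/2}$ is at most $C$ times the hyperbolic metric of $X$ at every point of $X_0$. By (ii), the boundary circles of the collars have $q$-length at most $C$.

Let $a_\gamma$ be the $q$-area of $N_\gamma$, so that $\sum_\gamma a_\gamma\leq1$. Apply Cauchy--Schwarz in the new flat coordinate on $N_\gamma$. It shows that some vertical segment crossing the cylinder has $q$-length at most $\sqrt{a_\gamma M}$. It also shows that some horizontal circle has $q$-length at most $\sqrt{a_\gamma/M}$.

\emph{The case $\alpha=\gamma\in\Gamma$.} Here $w\bar m=\iota(\lambda,\lambda_\gamma)\leq1$. Using the horizontal circle and \eqref{eq:M}, we get
\[
|\lambda|_{X'}\leq\frac w{\sqrt M}\leq\frac1{\bar m\sqrt M}\leq1 .
\]

\emph{The case $\alpha\notin\Gamma$.} Start from the $X$-geodesic representative of $\alpha$. Its part in $X_0$ has $q$-length at most $C\ell_X(\alpha)$.

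Replace each of its arcs in $N_\gamma$ by the following path, which is homotopic to the arc relative to its endpoints. Go along the lower boundary, for less than one turn, to the chosen vertical segment. Climb to the chosen horizontal circle and go round it the required number of times. Then finish climbing, and go along the upper boundary for less than one turn. The number of turns round the horizontal circle is at most $|s-\theta|+2$.

Write $m=m(\lambda)$, and suppose $m>0$. By \eqref{eq:s} and \eqref{eq:M}, the total $q$-length of the new paths in $N_\gamma$, multiplied by $w$, is at most
\[
m\left(C+\sqrt{a_\gamma M}+\Big(\frac1{m\bar m}+6\Big)\sqrt{\frac{a_\gamma}M}\right)\leq C'm+2\sqrt{a_\gamma},
\]
where $C'$ is absolute. By (iii) we have $\sum_\gamma\iota(\lambda,\gamma)\leq\ell_X(\lambda)$. By Cauchy--Schwarz we have $\sum_\gamma\sqrt{a_\gamma}\leq\sqrt\xi$. Summing over $\gamma$ gives the required bound.

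\emph{Equivariance.} The group $H$ acts on $X$ by orientation-preserving isometries. Between collars these have the form $u+iv\mapsto\pm(u+iv)+\mathrm{const}$. Such maps preserve displacements of arcs, and they preserve constant Beltrami coefficients. Since $H$ preserves $K$, we can use the same $\theta$ and $M$ for all the curves in an $H$-orbit of $\Gamma$. The Beltrami coefficient of $X'$ is then $H$-invariant, so $H$ fixes $X'$.
\end{proof}

\section{Classification of sets of bounded intersection}\label{sec:class}

Set $C_0:=\big(2\sqrt\pi\,C_1+\sqrt6\big)^2$. Note that $\xi\leq\frac32|\chi|$.

\subsection{Binding sets}
\begin{prop}[The binding case]\label{prop:bind}
Let $K\subset\ML$ bind, with $\pair KK<\infty$, and let $H<\Mod(S)$ be a finite group that preserves $K$. There is $X\in\T$, fixed by $H$, such that $\Ext_X(\lambda)\leq C_0|\chi|\pair KK$ for all $\lambda\in K$.
\end{prop}
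\begin{proof}
Since $K$ binds, $\pair KK>0$, and we rescale so that $\pair KK=1$. Fix $o\in\T$. The unit sphere of $|\cdot|_o$ is compact, so there are a finite set $K_*\subset K$ and $\eta>0$ with
\[
\pair{K_*}\mu\geq2\eta\,|\mu|_o\qquad\text{for all }\mu\in\ML .
\]
Taking $\mu\in K$ shows that the closure $\overline K$ is compact.

Choose finite $H$-invariant sets $K_j$ of weighted curves that converge to $\overline K$ in the Hausdorff topology. By continuity of $\iota$ we have $\pair{K_j}{K_j}\to1$. For large $j$ we also have
\begin{equation}\label{eq:eta}
\pair{K_j}\mu\geq\eta\,|\mu|_o\qquad\text{for all }\mu\in\ML,
\end{equation}
so $K_j$ binds. After a rescaling by factors tending to $1$, we may assume $\pair{K_j}{K_j}=1$.

Propositions \ref{prop:hyp} and \ref{prop:surgery} give points $X_j$, fixed by $H$, such that every $\lambda\in K_j$ satisfies
\[
|\lambda|_{X_j}\leq2C_1\sqrt{\pi|\chi|}+2\sqrt\xi\leq D:=\sqrt{C_0|\chi|}.
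\]
If $\mu\in B_{X_j}$, then $\pair{K_j}\mu\leq D$ by Theorem \ref{thm:ext}, and hence $|\mu|_o\leq D/\eta$ by \eqref{eq:eta}. Therefore $d(o,X_j)\leq\log(D/\eta)$.

The space $\T$ is proper, so a subsequence of $(X_j)$ converges to a point $X$ fixed by $H$. By continuity of extremal length, $|\lambda|_X\leq D$ on $K$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:A}]
Suppose that $d(X_i,X_j)\leq r_i+r_j$ for all $i,j$. Put
\[
K=\bigcup_ie^{-r_i}B_{X_i}.
\]
This set binds, and $\pair KK\leq1$ by Theorem \ref{thm:ext}. For the point $X$ given by Proposition \ref{prop:bind},
\[
e^{d(X,X_i)}=\max_{\lambda\in B_{X_i}}|\lambda|_X\leq e^{r_i}\sqrt{C_0|\chi|}=e^{r_i+\delta_S}.\qedhere
\]
\end{proof}

\subsection{General sets}
\begin{proof}[Proof of Theorem \ref{thm:B}]
The last assertion is Proposition \ref{prop:bind}. In general, choose a sequence $(\lambda_j)_{j\geq1}$ that is dense in $K$, and form the current
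\[
c=\sum_j\frac{2^{-j}}{1+|\lambda_j|_o}\,\lambda_j .
\]
Let $c=\lambda+\Gamma+\alpha$ and $A$ be as in Theorem \ref{thm:EM}, with everything realized geodesically. Let $\Lambda$ be the union of $\supp\lambda$, $\supp\Gamma$ and the non-peripheral components of $\partial A$. It is a geodesic lamination that misses the interior of $A$.

The currents supported on a given closed set of geodesics form a closed set. So every leaf of every $\mu\in K$ belongs to the support of $c$, and therefore lies in $\Lambda$ or in the interior of $A$. This gives a splitting $\mu=\mu_\Lambda+\sum_k\mu_k$, where $\mu_k\in\ML(A_k)$ and the $A_k$ are the components of $A$. Leaves of $\Lambda$ cross neither each other nor the leaves in $A$. Hence
\[
\iota(\mu,\mu')=\sum_k\iota(\mu_k,\mu'_k)\qquad\text{for }\mu,\mu'\in K .
\]
The set $K_k=\{\mu_k:\mu\in K\}$ therefore satisfies $\pair{K_k}{K_k}\leq\pair KK$.

No $A_k$ is a pair of pants, because $\alpha$ restricts on $A_k$ to a non-zero sum of laminations. Moreover $K_k$ binds $A_k$. Indeed, a non-zero $\nu\in\ML(A_k)$ has $\iota(\nu,c)=\iota(\nu,\alpha)>0$, so it crosses some $\lambda_j$, and the crossing takes place in $A_k$. Now apply Proposition \ref{prop:bind} on each $A_k$ and add the resulting inequalities.
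\end{proof}

\section{The injective hull}\label{sec:hull}

\subsection{Self-polar sets}
Let $K\in\E$. Since $K$ is the polar of a compact set, it is a star-shaped neighbourhood of $0$. For $t>0$, we have $\lambda\in tK$ if and only if $\pair K\lambda\leq t$. It follows that
\begin{equation}\label{eq:gauge}
\pair K{K'}=\min\{t:K'\subset tK\}=\sup_{\lambda\neq0}\frac{\pair K\lambda}{\pair{K'}\lambda}\qquad\text{for }K,K'\in\E .
\end{equation}
The left side is symmetric in $K$ and $K'$. The middle expression then shows that $d=\log\pair\cdot\cdot$ is a metric on $\E$. By Theorem \ref{thm:ext}, each $B_X$ belongs to $\E$, and $X\mapsto B_X$ is an equivariant isometric embedding. From now on we regard $\T$ as a subset of $\E$.

\begin{lemma}[Completion to a self-polar set]\label{lem:zorn}
If $U\subset\ML$ is a neighbourhood of $0$ with $\pair UU\leq1$, then $U\subset K\subset U^\circ$ for some $K\in\E$.
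\end{lemma}
\begin{proof}
By Zorn's lemma, there is a maximal set $K\supset U$ with $\pair KK\leq1$, that is, with $K\subset K^\circ$. Every $\mu\in\ML$ has $\iota(\mu,\mu)=0$. So any $\mu\in K^\circ$ could be added to $K$, and maximality gives $K=K^\circ$. In particular $K$ is closed and contained in $U^\circ$. The set $U^\circ$ is compact because $U$ contains a multiple of $B_o$.
\end{proof}

\begin{lemma}[Distances are detected by $\T$]\label{lem:tight}
For all $K,K'\in\E$,
\[
d(K,K')=\sup_{X\in\T}\big(d(K,X)-d(K',X)\big).
\]
\end{lemma}
\begin{proof}
The inequality $\geq$ is the triangle inequality. For the converse, let $T$ be the Dehn twist about a curve $\gamma$. For all $\lambda,\mu\in\ML$ and $N\geq1$ we have
\[
\big|\iota(T^N\mu,\lambda)-N\iota(\mu,\gamma)\iota(\gamma,\lambda)\big|\leq\iota(\mu,\lambda),
\]
by \cite[Appendix to Expos\'e 4]{FLP} and continuity. Taking the supremum over $\mu\in B_o$ and $\lambda\in K$ gives
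\[
\tfrac1N\pair K{B_{T^No}}\longrightarrow|\gamma|_o\,\pair K\gamma .
\]
The same holds for $K'$. So $d(K,T^No)-d(K',T^No)$ converges to $\log\big(\pair K\gamma/\pair{K'}\gamma\big)$. By \eqref{eq:gauge} and the density of weighted curves, the supremum of these limits over $\gamma$ is $d(K,K')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
\emph{Injectivity.} Suppose that $K_i\in\E$ and $d(K_i,K_j)\leq r_i+r_j$ for all $i,j$. Apply Lemma \ref{lem:zorn} to $U=\bigcup_ie^{-r_i}K_i$. The resulting $K\in\E$ satisfies $K\subset U^\circ\subset e^{r_i}K_i$. So $d(K,K_i)\leq r_i$ for all $i$.

\emph{Minimality.} Let $\E'$ be an injective subspace with $\T\subset\E'\subset\E$. There is a $1$-Lipschitz retraction $p\colon\E\to\E'$. It fixes $\T$, so Lemma \ref{lem:tight} gives
\[
d(pK,K)=\sup_{X\in\T}\big(d(pK,X)-d(K,X)\big)\leq0 .
\]
Hence $\E'=\E$, and $\E$ is the injective hull of $\T$.

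\emph{Properness.} By \eqref{eq:gauge}, the map $K\mapsto\log\pair K\cdot$ embeds $\E$ isometrically in the space of continuous functions on the unit sphere of $|\cdot|_o$. If $d(K,o)\leq r$, then $e^{-r}B_o\subset K\subset e^rB_o$. The form $\iota$ is uniformly continuous on compact sets, so the corresponding functions are uniformly bounded and equicontinuous. By Arzel\`a--Ascoli, balls in $\E$ are totally bounded. Injective spaces are complete, so $\E$ is proper.

\emph{Density of $\T$.} Each $K\in\E$ binds and has $\pair KK=1$. Proposition \ref{prop:bind} gives $X\in\T$ with $d(K,X)=\log\max_{\lambda\in K}|\lambda|_X\leq\delta_S$.
\end{proof}

\subsection{The constant must grow}
Choose oriented curves $a_1,b_1,\dots,a_g,b_g$ such that $a_j$ meets $b_j$ once, positively, and all other pairs are disjoint. Let $a=\sum_ja_j\in\ML$. The set $K_0=\{a,b_1,\dots,b_g\}$ satisfies $\pair{K_0}{K_0}=1$.

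\begin{lemma}[A set that is long on every surface]\label{lem:lower}
For every $X\in\T$ we have $\max_{\lambda\in K_0}\Ext_X(\lambda)\geq\sqrt g$.
\end{lemma}
\begin{proof}
Call the maximum $E$. Let $y_j\in[0,1]$ be the height coordinate on the cylinder about $a_j$ in the Jenkins--Strebel differential of $a$. For $\e\in\{\pm1\}^g$, the functions $\e_jy_j$ glue to a continuous map to $\RR/\ZZ$. Its differential $\omega_\e$ is a closed $1$-form with $\|\omega_\e\|_{L^2}^2=\Ext_X(a)\leq E$. With the $y_j$ suitably oriented, $\omega_\e$ is Poincar\'e dual to $\sum\e_j[a_j]$ on the closed surface. In the same way, each $[b_j]$ is dual to a closed form $\beta_j$ with $\|\beta_j\|_{L^2}^2\leq E$.

The average of $\|\sum\e_j\beta_j\|^2_{L^2}$ over all $\e$ equals $\sum\|\beta_j\|^2_{L^2}$, which is at most $gE$. For some choice of $\e$ we therefore have
\[
g=\Big|\int\omega_\e\wedge\sum_j\e_j\beta_j\Big|\leq\sqrt E\sqrt{gE}.\qedhere
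\]
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem \ref{thm:A}]
Apply Lemma \ref{lem:zorn} to the union of $K_0$ and a small multiple of $B_o$. This gives $K\in\E$ containing $K_0$. By Lemma \ref{lem:lower}, $d(K,Y)\geq\frac14\log g$ for every $Y\in\T$.

Suppose that $\T$ is $\delta$-coarsely injective. The radii $r_X=d(K,X)$, for $X\in\T$, satisfy $d(X,X')\leq r_X+r_{X'}$. So some $Y\in\T$ has $d(Y,X)\leq d(K,X)+\delta$ for all $X\in\T$. By Lemma \ref{lem:tight}, $d(Y,K)\leq\delta$. Hence $\delta\geq\frac14\log g$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Geometry up to additive error}
By Theorem \ref{thm:C}, there is a map $\pi\colon\E\to\T$ that is the identity on $\T$ and moves each point by at most $\delta=\delta_S$.

\begin{proof}[Proof of Corollary \ref{cor:D}]
(a) Extend the given map to a $1$-Lipschitz map $Z\to\E$, and compose with $\pi$.

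(b) By \cite[Proposition 3.8]{Lang}, an injective space has a family of constant speed geodesics which satisfies the three inequalities with no error term, for all of its isometries. Take this family in $\E$ and compose with $\pi$.

(c) The lower bound is the triangle inequality. For the upper bound, let $r=\frac12\diam(HX)$. The set $K=\bigcup_{h\in H}e^{-r}B_{hX}$ binds, is $H$-invariant, and has $\pair KK\leq1$. Proposition \ref{prop:bind} gives $Y\in\operatorname{Fix}H$ with $d(Y,X)\leq r+\delta$.

(d) The limit $\tau(\Sigma)$ exists by subadditivity and does not depend on $X$. The lower bound is again the triangle inequality. For the upper bound, let $t>\tau(\Sigma)$, and write $\|\varphi\|$ for word length in the group generated by $\Sigma$. There is $b\geq0$ with $d(X,\varphi X)\leq t\|\varphi\|+2b$ for all $\varphi$ in this group. The function
\[
f(Y)=b+\inf_\varphi\big(d(Y,\varphi X)+t\|\varphi\|\big)
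\]
then satisfies $f(Y)+f(Y')\geq d(Y,Y')$ for all $Y,Y'\in\T$. It also satisfies $|f\circ s^{-1}-f|\leq t$ for $s\in\Sigma$.

By \cite[Propositions 3.1 and 3.7]{Lang}, there is a map from the set of functions with the first property to the injective hull, which is $1$-Lipschitz for the supremum distance and commutes with isometries. It sends $f$ to a point $K\in\E$ with $d(K,sK)\leq t$ for all $s\in\Sigma$. Each $s\in\Sigma$ then moves $\pi(K)$ by at most $t+2\delta$. Now let $t$ decrease to $\tau(\Sigma)$.
\end{proof}

\subsection{Systems of curves}
\begin{proof}[Proof of Corollary \ref{cor:E}]
Let $K$ be a finite $k$-system. For small $\eta>0$, the set $K'=K\cup\eta B_o$ binds and has $\pair{K'}{K'}\leq k$. By Proposition \ref{prop:bind}, $K\subset\{\Ext_X\leq C_0|\chi|k\}$ for some $X$.

Next we show that, for $L\geq1$, the number of curves with $\Ext_X\leq L$ is $O(L^\xi)$, uniformly in $X$. Implied constants depend only on $S$. Let $P$ be a shortest pants decomposition of $X$, and put $l_\gamma=\Ext_X(\gamma)$ for $\gamma\in P$. These numbers are bounded above. By \cite[Theorem 4.2]{Min96}, in the form of \cite[Theorem 2.3]{Raf}, a curve $\alpha\notin P$ satisfies
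\[
\Ext_X(\alpha)\asymp\sum_{\gamma\in P}\Big(\frac1{l_\gamma}+l_\gamma\operatorname{twist}_\gamma(\alpha,X)^2\Big)\iota(\alpha,\gamma)^2 .
\]
The curve $\alpha$ is determined by its Dehn--Thurston coordinates $(m_\gamma,t_\gamma)_{\gamma\in P}$, where $m_\gamma=\iota(\alpha,\gamma)$. If $m_\gamma=0$, then $t_\gamma=0$. Otherwise the bound $\Ext_X(\alpha)\leq L$ leaves $O(\sqrt{Ll_\gamma})$ values for $m_\gamma$. For each of them it leaves $O(m_\gamma+\sqrt{L/l_\gamma})$ values for $t_\gamma$. So each pair $(m_\gamma,t_\gamma)$ takes $O(L)$ values, which proves the claim.

Finite $k$-systems therefore have $O(k^\xi)$ elements, and so every $k$-system is finite. Conversely, the curves with $\Ext_o\leq k$ form a $k$-system by Theorem \ref{thm:ext}. The functions $|\cdot|_o$ and $\ell_o$ are comparable on $\ML$, so Mirzakhani's theorem \cite{Mir} shows that for large $k$ there are at least a positive multiple of $k^\xi$ such curves.
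\end{proof}

\end{document}
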